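# Resurgence of the formal WKB solutions of a singularly perturbed system of arbitrary rank

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

### 1.1 Presentation

Semiclassical analysis deals with linear differential equations containing a small parameter $\varepsilon$, the prototype being the Schrödinger equation $\varepsilon^2Y''=V(z)Y$. Their WKB expansions usually diverge. Voros [V] and Écalle [E] predicted that these expansions are resurgent, in the sense that their Borel transforms can be continued endlessly. Exact WKB analysis rests on this property [DP]. The closest results known to us are the following.

- Rasoamanana [R] obtains a family of resurgent WKB solutions of Airy type for $\psi''=(z\varepsilon^{-2}+F(z))\psi$, with $F$ entire.
- Getmanenko and Tamarkin [GT] continue solutions of the Borel-transformed Schrödinger equation in cut cones, for potentials with finitely many zeros.
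- Nikolaev [N] proves resurgence, and summability in suitable directions, for second-order meromorphic equations on a compact curve whose quadratic differential has only simple zeros.
- Simpson [S1, S2] continues the Laplace transform of the transport matrix of a pencil of holomorphic connections on a compact curve. The rank is arbitrary, but the Higgs field is diagonal or generic.

We remove the restrictions on the rank, the turning points, the poles and the lower-order terms. We also allow noncompact curves.

Let $\bar X$ be a connected Riemann surface and $Z\subset\bar X$ a closed discrete set. Put $X=\bar X\setminus Z$, with universal cover $\tilde X$. We study
$$\varepsilon\,dY+AY=0,\qquad A=\sum_{m\ge0}\varepsilon^mA_m, \tag{1}$$
where the $A_m$ are $r\times r$ matrices of holomorphic 1-forms on $\tilde X$. We assume:

- **(H1)** The characteristic polynomial of $A_0$ is meromorphic on $\bar X$, and has the same number $N\ge2$ of distinct roots $\lambda_1,\dots,\lambda_N$ at every point of $X$.
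- **(H2)** The series $\sum A_m\zeta^m/m!$ converges locally uniformly on $\tilde X\times\mathbb C$.
- **(H3)** Every subset of $X$ that is bounded for the metric $\min_{i\ne j}|\lambda_i-\lambda_j|$ is relatively compact in $\bar X$.

Thus $Z$ contains the turning points and the poles. Condition (H2) holds if $A$ is polynomial or convergent in $\varepsilon$. Condition (H3) is empty when $\bar X$ is compact, and it cannot be omitted in general (Section 2). For $m\geq1$, nothing is required of $A_m$ near $Z$ or at infinity.

Let $S_j$ be a primitive of $\lambda_j$ on $\tilde X$. If $A_0$ is diagonalizable, the resolvent of (1) from $y$ to $x$ is formally a sum of *WKB matrices*
$$\Phi_j=e^{-(S_j(x)-S_j(y))/\varepsilon}\sum_{m\ge0}E_{j,m}(x,y)\varepsilon^m ,$$
whose columns span all WKB solutions. Their Borel transforms are
$$\hat\Phi_j(x,y,\xi)=\sum_{m\ge0}E_{j,m}(x,y)\frac{(\xi-S_j(x)+S_j(y))^m}{m!}.$$

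**Theorem 1.1.** *Assume (H1)–(H3).*

1. *The major $G(x,y,\xi)$ of the resolvent, defined in §4.1.1, is resurgent, whatever the Jordan form of $A_0$.*
2. *If $A_0$ is diagonalizable, for instance if $N=r$, each $\hat\Phi_j$ converges near $\xi=S_j(x)-S_j(y)$ and is resurgent.*
3. *If $\bar X$ is compact, one can take $\#\mathcal S_{Q,L}=O(L^\kappa)$ as $L\to\infty$ in Definition 1.3. The exponent $\kappa$ depends only on $X$ and the $\lambda_i$.*

The next two definitions make this precise and locate the singularities.

**Definition 1.2.** A *cusp* $\mathfrak c$ is a component of the preimage in $\tilde X$ of a small punctured disc about a point of $Z$. Write $i\sim_{\mathfrak c}j$ if $S_i-S_j$ has a finite limit $(S_i-S_j)(\mathfrak c)$ at the puncture. A *reflected action* is a function
$$\sigma(x,y)=S_{i_n}(x)-S_{i_0}(y)+\sum_{k=1}^n(S_{i_{k-1}}-S_{i_k})(\mathfrak c_k),\qquad n\ge0,\quad i_{k-1}\sim_{\mathfrak c_k}i_k. \tag{2}$$
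These functions form a countable set $\mathcal S$.

**Definition 1.3.** A holomorphic germ at a point $P\in\tilde X^2\times\mathbb C$ is *resurgent* if, for every compact $Q\subset\tilde X$ and every $L>0$, there is a finite set $\mathcal S_{Q,L}\subset\mathcal S$ with the following property. The germ continues analytically along every piecewise $C^1$ path $(x,y,\xi):[0,1]\to Q^2\times\mathbb C$ that starts at $P$, has length at most $L$, and satisfies
$$\xi(t)\ne\sigma(x(t),y(t))\qquad(t>0,\ \sigma\in\mathcal S_{Q,L}).$$

Length is measured with any fixed metric on $\tilde X$ and the Euclidean metric on $\mathbb C$. For fixed $x,y$, this gives endless continuability in the sense of [CNP].

The theorem covers scalar equations of any order with rational coefficients and generically simple characteristic roots. It also covers Schrödinger equations with entire potential and complete metric. From it we deduce the extension of the resurgence theorem of [R] to turning points of every order.

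### 1.2 Contents

Section 2 treats a model that shows the role of the hypotheses. Section 3 constructs the formal solutions. Section 4 proves Theorem 1.1 in two steps.

1. We write $G$ as a sum of iterated integrals and deform their domains.
2. We recover the $\hat\Phi_j$ as differences of branches of $G$.

The idea of deforming these domains is Simpson's [S1, S2], but our deformation is different. We embed all the simplices in one compact space, the relaxed controls of control theory, and run a single pseudo-gradient flow in the manner of Palais [P]. Compactness then gives estimates that are uniform in the dimension.

Section 5 contains applications and Section 6 open questions. The appendix collects standard facts on Gevrey series.

### 1.3 Convention

We replace $X$ by a finite cover on which the $\lambda_i$ are single-valued, and $\bar X$ by the corresponding branched cover. This preserves $\tilde X$, its cusps and the hypotheses. The $\lambda_i$ are now meromorphic on $\bar X$. For a cusp over $q\in Z$, the relation $i\sim_{\mathfrak c}j$ means that $\lambda_i-\lambda_j$ is holomorphic at $q$, and we also write it $i\sim_qj$.

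Fix $o\in\tilde X$ and normalize $S_i(o)=0$. The function $w=S_1-S_2$ is a local coordinate at every point of $\tilde X$. Derivatives and tangent vectors are expressed in this coordinate. We put $f_i=\lambda_i/dw$ and $f_{ij}=f_i-f_j$, and abbreviate other differences in the same way.

To a Laurent series $h=\sum_{m\ge m_0}h_m\varepsilon^m$ we attach its *major*
$$\check h(\zeta)=\sum_m h_mk_m(\zeta),\qquad k_m=\frac{\zeta^m}{2\pi\mathrm i\,m!}\Big(\log\zeta-\sum_{l=1}^m\frac1l\Big)\ \ (m\ge0),\qquad k_{m-1}=k_m'\ \ (m\in\mathbb Z).$$
One turn around $0$ adds $\hat h(\zeta)=\sum_{m\ge0}h_m\zeta^m/m!$ to $\check h$. For a power series we put $\|h\|_R=\sum|h_m|R^m/m!$. This norm is submultiplicative.

## 2. The case of a triangular system

On a plane domain, take
$$A=\begin{pmatrix}0&0\\-f(x)&1\end{pmatrix}dx .$$
The eigenvalues are $0$ and $dx$. The first WKB solution has components $1$ and $\sum(-\varepsilon)^mf^{(m)}(x)$. The Borel transform of the second component is $f(x-\xi)$. Three conclusions follow.

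- If $\bar X=\mathbb C$ and $f$ is singular at $q\in Z$, the reflected action $\xi=x-q$ is an actual singularity.
- If $\bar X$ is the unit disc and $f$ has a natural boundary, then (H1) and (H2) hold but resurgence fails. So (H3) cannot be omitted.
- Since $f$ may be any entire function, (H1)–(H3) imply no bound on the growth in $\xi$. In particular they do not imply Borel summability.

## 3. Formal WKB analysis in the general case

### 3.1 Existence of formal WKB solutions

The generalized eigenspaces of $A_0$ form holomorphic bundles on $\tilde X$. Since $\tilde X$ is a curve, the generic kernels of the powers of the nilpotent part of $A_0$ extend to subbundles. As $\tilde X$ is a disc or a plane, holomorphic bundles on it are trivial and their extensions split. A gauge transformation independent of $\varepsilon$ therefore turns (1) into
$$dY=(-\varepsilon^{-1}\Lambda+B\,dw)Y,\qquad\Lambda=\sum_i\lambda_i\Pi_i,\qquad B=\varepsilon^{-1}B_{-1}+B_+. \tag{3}$$
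Here the $\Pi_i$ are constant diagonal projectors. The matrix $B_{-1}$ is strictly upper triangular, and vanishes if $A_0$ is diagonalizable. The power series $B_+=\sum_{m\ge0}B_m\varepsilon^m$ has $\|B_+\|_R$ locally bounded on $\tilde X$ for every $R$. It suffices to prove Theorem 1.1 for (3).

Suppose that $B_{-1}=0$. Then $T\sum_je^{-S_j/\varepsilon}\Pi_j$ solves (3) exactly when $\varepsilon\,dT+[\Lambda,T]=\varepsilon BT\,dw$. For the blocks of $T=\sum T_m\varepsilon^m$, with $i\ne j$, this reads
$$T_0^{ij}=0,\qquad f_{ij}T^{ij}_{m+1}=(BT)^{ij}_m-(T^{ij}_m)',\qquad (T_m^{jj})'=(BT)_m^{jj}. \tag{4}$$
For each $x_0$ there is a unique solution with $T^{jj}(x_0,\varepsilon)=\Pi_j$, and it is invertible. Two invertible solutions differ on the right by a block-diagonal series independent of $x$.

### 3.2 The WKB matrices

The series $E_j(x,y)=T(x)\Pi_jT(y)^{-1}$ is therefore canonical. It defines $\Phi_j$.

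**Proposition 3.1.** *The series $\hat\Phi_j$ converges in a neighbourhood of the hypersurface $\xi=S_j(x)-S_j(y)$.*

*Proof.* Near the diagonal $x=y$ this follows from Lemma A.1. The identity $E_j(x,z)=E_j(x,y)E_j(y,z)$ extends it to all of $\tilde X^2$. ∎

## 4. Resurgence of the WKB solutions

### 4.1 Construction of a major

#### 4.1.1 Integral representation

Let $\mathcal R(x,y)$ be the solution of (3) with $\mathcal R(y,y)=1$. We regard it as a formal power series in $w(x),w(y)$ at $(o,o)$, whose coefficients are Laurent series in $\varepsilon$. Taking the major of each coefficient defines $G(x,y,\xi)$. We consider $G$ near $(o,o,\xi_0)$, with a chosen value of $\log\xi_0$. Here $\xi_0$ is small and lies outside the countable set $\{\sigma(o,o):\sigma\in\mathcal S\}$, which contains $0$.

For a word $I=(i_0,\dots,i_n)$ and points $x_0=y,x_1,\dots,x_n,x_{n+1}=x$, put
$$S_I=\sum_{k=0}^n\big(S_{i_k}(x_{k+1})-S_{i_k}(x_k)\big),\qquad B_I=\Pi_{i_n}B(x_n)\Pi_{i_{n-1}}\cdots B(x_1)\Pi_{i_0}.$$
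Variation of constants expresses $\mathcal R$ as the sum of the iterated integrals of $e^{-S_I/\varepsilon}B_I$. By Lemma A.2, $G$ is the Taylor series of
$$\sum_{n,I}\int_{\Gamma_I}\check B_I(x_1,\dots,x_n;\xi-S_I)\,dw(x_1)\wedge\dots\wedge dw(x_n), \tag{5}$$
where $\Gamma_I$ is the simplex of ordered points on the $w$-segment from $y$ to $x$. Convergence is proved below.

To deform all the $\Gamma_I$ at once, introduce
$$\mathcal M=\Big\{\mu\in L^\infty([0,1],\mathbb R^N):\mu_i\ge0,\ \sum\mu_i=1\Big\},\qquad\mathcal L=L^1([0,1],\mathbb C^N).$$
We give $\mathcal M$ the weak-* topology, which is compact and metrizable. We give $\mathcal L$ the norm topology. For $x,y\in\tilde X$, $\mu\in\mathcal M$ and $a\in\mathcal L$, set
$$c=w(x)-w(y)-\int_0^1\sum_i\mu_ia_i,\qquad u_i=\mu_i(a_i+c).$$
Call $(x,y,\mu,a)$ a *state* if there is a path $p:[0,1]\to\tilde X$ from $y$ to $x$ with
$$w(p(s))=w(y)+\int_0^s\sum_iu_i .$$
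One may think of $u_i$ as the part of the velocity of $p$ carried by the sheet $i$. The *action* of the state is
$$W=\int_0^1\sum_if_i(p)\,u_i .$$

The primitives of the $u_i$ depend continuously on $(x,y,\mu,a)$ in the uniform norm. Indeed, along a convergent sequence they converge pointwise and are equicontinuous. Hence the states form an open set, and $p$ depends continuously on the state. The same is true of $W$, which pairs $\mu$ with a continuously varying element of $\mathcal L$.

**Proposition 4.1.** *The series (5) converges near $(o,o,\xi_0)$. Let $\gamma(t)=(x(t),y(t),\xi(t))$ be a path from this point. Suppose that $a:[0,1]\times\mathcal M\to\mathcal L$ is continuous, that $a(0,\mu)=0$, and that every $(x(t),y(t),\mu,a(t,\mu))$ is a state with $W\ne\xi(t)$. Then $G$ continues along $\gamma$.*

*Proof.* By compactness, the last hypothesis survives a small uniform perturbation of $a$. By the Stone–Weierstrass theorem, we may thus assume that $a(t,\mu)(s)$ is a polynomial in $t$, $s$ and finitely many moments $\int s^k\mu_i\,ds$. Subtracting its value at $t=0$ restores $a(0,\mu)=0$. We define $\log(\xi(t)-W)$ on $[0,1]\times\mathcal M$ by continuity from $t=0$.

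Fix $t_0$. Choose a small polydisc $U$ about $\gamma(t_0)$ and a small interval $J$ about $t_0$. For $(x,y,\xi)\in U$, $t\in J$ and all $\mu$, the quadruple $(x,y,\mu,a(t,\mu))$ is then a state. Its path stays in a fixed compact subset of $\tilde X$, and $\log(\xi-W)$ is continuous and bounded.

Let $\Delta_n=\{0=s_0\le s_1\le\dots\le s_n\le s_{n+1}=1\}$. To a word $I$ and a point $\mathbf s\in\Delta_n$, associate the $\mu$ with $\mu_{i_k}=1$ on $(s_k,s_{k+1})$. Define
$$\Gamma_I^t(\mathbf s)=(p(s_1),\dots,p(s_n)).$$
This chain is smooth in $(t,\mathbf s)$ and holomorphic in $(x,y)$, and $S_I=W$ on it. Let $G_t$ be the series (5) taken over these chains. At $t=0$ they are the original simplices. We now estimate the terms of $G_t$, with constants independent of $n$ and $I$.

*The Jacobian.* Put
$$e_k=w(p(s_k))-w(p(s_{k-1}))=\int_{s_{k-1}}^{s_k}(a_{i_{k-1}}+c)\,ds .$$
The derivative of any moment of $\mu$ with respect to $s_l$ has modulus at most $1$. Since $a$ and $c$ are fixed polynomials in finitely many moments,
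$$|\partial e_k/\partial s_l|\le C(\delta_{k,l}+\delta_{k-1,l}+s_k-s_{k-1}).$$
Each column of this matrix has $\ell^1$ norm at most $3C$. Hence
$$|\det(\partial w(p(s_k))/\partial s_l)|=|\det(\partial e_k/\partial s_l)|\le(3C)^n .$$

*The integrand.* Expand $B_I$ into $2^n$ terms according to (3). A term with $r$ consecutive factors $B_{-1}$ vanishes. Every other term is $\varepsilon^{-k}h$, where $k\le n-\lfloor n/r\rfloor$ and $h$ is a power series with $\|h\|_R\le C_R^n$ for all $R$. Its major is $\partial_\zeta^k\check h$. Taking $R$ large and using Cauchy's inequalities, we get
$$|\check B_I|\le C^{n+1}(n-\lfloor n/r\rfloor)!$$
on the chain.

There are $N^{n+1}$ words, and $\Delta_n$ has volume $1/n!$. So $G_t$ is dominated by a series $\sum C^{n+1}/\lfloor n/r\rfloor!$, and is holomorphic on $U$.

Finally, the integrand of (5) is a holomorphic form of top degree, so it is closed. The faces of $\Delta_n$ are mapped into the hypersurfaces $x_k=x_{k+1}$, $0\le k\le n$, on which this form restricts to zero. By Stokes' theorem, $G_t=G_{t_0}$ on $U$ for $t\in J$. The $G_t$ therefore continue $G$ along $\gamma$. ∎

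It remains to construct $a(t,\mu)$. The dimension $n$ plays no further role.

#### 4.1.2 Counting the reflected actions

Let $\bar X_0\subset\bar X$ be a compact connected subsurface whose boundary is smooth, possibly empty, and disjoint from $Z$. Put $X_0=\bar X_0\setminus Z$, and assume that $o$ lies over its interior. About the points $q\in Z\cap\bar X_0$, choose small disjoint coordinate discs $(D_q,t_q)$ that avoid the boundary and the image of $o$.

Choose a conformal metric $g=|dw|/\rho$ on $X_0$ equal to $|dt_q/t_q|$ on each $D_q$. In §§4.1.2–4.1.3, constants may depend on $X_0$ and on the choices made on it. Put
$$\theta=\Big(\sum_{i<j}|f_{ij}|^{-2}\Big)^{-1/2}.$$
This smooth function on $X$ satisfies $\theta\le\min_{i\ne j}|f_{ij}|\le N\theta$.

Near each $q$, both $\rho$ and $|f_{ij}|$ are a power of $|t_q|$ times a smooth positive function. Hence, on $X_0$,
$$|\nabla\rho|\le C,\qquad\rho|f_{ij}'|\le C|f_{ij}|,\qquad\rho|\nabla\theta|\le C\theta. \tag{6}$$
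Moreover $\rho|f_{ij}|\asymp|t_q|^{1+\operatorname{ord}_q\lambda_{ij}}$ near $q$. So there is $c_0>0$ such that, for $i\ne j$,
$$(\rho|f_{ij}|)(z)<c_0\ \Longrightarrow\ z\in D_q\text{ for some }q\text{ with }i\sim_qj,\ \text{ and }\ \Big|\int_z^q\lambda_{ij}\Big|\le C(\rho|f_{ij}|)(z). \tag{7}$$

A *test family* is a family $\alpha=(\alpha_1,\dots,\alpha_N)$ of smooth closed $\mathbb R^\kappa$-valued 1-forms on $X_0$ with two properties. On each $D_q$, every $\alpha_i$ is a constant multiple of $d\arg t_q$. Also $\alpha_i=\alpha_j$ on $D_q$ whenever $i\sim_qj$. A test family satisfies
$$|\alpha_{ij}|+\rho|\nabla\alpha_{ij}|\le C|f_{ij}|. \tag{8}$$
Indeed, on $D_q$ the left side vanishes if $i\sim_qj$. Otherwise it is $O(1/\rho)$, while $\rho|f_{ij}|$ is bounded below. By (6), the family $\lambda$ also satisfies (8).

A *broken path* is a path in $\tilde X$ lying over $X_0$ and cut into arcs labelled $i_0,\dots,i_n$. We require the $k$-th junction to lie over a disc $D_{q_k}$ with $i_{k-1}\sim_{q_k}i_k$. The cusps containing the junctions determine a reflected action by (2). We write $\int\alpha$ for the sum over $k$ of the integrals of $\alpha_{i_k}$ on the $k$-th arc.

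**Lemma 4.2.** *There is a test family $\alpha$ with the following property. Let $Q\subset\tilde X$ be a closed disc containing $o$ and lying over $X_0$. Then the broken paths with ends in $Q$ and $|\int\alpha|\le M$ determine only $O((1+M)^\kappa)$ reflected actions.*

*Proof.* Prolonging the first and last arcs to $o$ inside $Q$ changes $\int\alpha$ by $O(1)$. So we may assume that both ends are $o$, and count the numbers $\sigma(o,o)$.

Choose $o_q\in D_q\setminus\{q\}$. Slide each junction inside its cusp to a point over $o_q$. This changes neither $\sigma$ nor $\int\alpha$.

Let $H$ be the first integral homology group of $X_0$ relative to the $o_q$ and the image of $o$. It is finitely generated. The arcs labelled $i$ add up to a class $\nu_i\in H$. Choose numbers $\tau_i(o_q)$ such that $\tau_i(o_q)-\tau_j(o_q)=\int_{o_q}^q\lambda_{ij}$ whenever $i\sim_qj$, and put $\tau_i(o)=0$. Then
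$$\sigma(o,o)=\sum_i\Big(\int_{\nu_i}\lambda_i+\tau_i(\partial\nu_i)\Big).$$

The right side is a homomorphism $H^N\to\mathbb C$. Consider the elements of $H^N$ with $\partial D_q$ in place $i$, $-\partial D_q$ in place $j$ and zero elsewhere, where $i\neq j$ and $i\sim_qj$. Let $H_0$ be the subgroup they generate. Since $\lambda_{ij}$ has no residue at such a $q$, the homomorphism vanishes on $H_0$. It therefore factors through the quotient map
$$\phi:H^N\to(H^N/H_0)/\text{torsion}\cong\mathbb Z^\kappa .$$

It suffices to find a test family with $\sum_i\int_{\nu_i}\alpha_i=\phi(\nu)$. De Rham's theorem gives closed forms with the required absolute periods. Subtracting exact forms makes them multiples of $d\arg t_q$ on each $D_q$. Adding differentials of functions that are constant on each $D_q$ then adjusts the relative periods. Since $\phi(H_0)=0$, we have $\alpha_i=\alpha_j$ on $D_q$ when $i\sim_qj$. ∎

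We fix this family $\alpha$.

#### 4.1.3 Moving the action

For a state whose path lies over the interior of $X_0$, and for $\beta=\alpha$ or $\lambda$, put
$$W_\beta=\int_0^1\sum_i\beta_i(p)[u_i],\qquad\ell=\int_0^1\theta(p)\sum_i|u_i| .$$
Thus $W_\lambda=W$. The quantity $\ell$ is defined for every state, and bounds the length of $p$ in the metric $\theta|dw|$.

Keep $\mu$ fixed, and let $x,y,a$ move with velocities $\dot x,\dot y\in\mathbb C$ and $b\in\mathcal L$. The velocities of $c$, $u_i$ and $p(s)$ are
$$\dot c=\dot x-\dot y-\int_0^1\sum_i\mu_ib_i,\qquad\dot u_i=\mu_i(b_i+\dot c),\qquad v(s)=\dot y+\int_0^s\sum_i\dot u_i .$$
The derivative of $W_\beta$, and an upper bound for that of $\ell$, are
$$\dot W_\beta=\int_0^1\sum_i\big(\beta_i[\dot u_i]+(\partial_v\beta_i)[u_i]\big),\qquad\dot\ell^+=\int_0^1\sum_i\big(\theta|\dot u_i|+|\nabla\theta||v||u_i|\big).$$
For fixed $b$, these depend continuously on the state and on $\dot x,\dot y$. As functions of $b$, the first is affine over $\mathbb R$ and the second is convex.

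The next lemma is the main estimate. It says that the action can be moved at a controlled cost unless it is close to a reflected action.

**Lemma 4.3.** *There is $C\ge1$ such that every state over the interior of $X_0$ admits a number $D\ge0$ with the following properties.*

1. *If $D>0$, then for each $z\in\mathbb C$ there is a motion with $\dot x=\dot y=0$ and*
$$\dot W=z,\quad\dot\ell^+\le6|z|,\quad|\dot W_\alpha|\le C|z|,\quad|v|\le\frac{2|z|}D\rho(p),\quad|b_i|\le\frac{4|z|}D|a_i+c| .$$
2. *If $CD<1$, there is a broken path from $y$ to $x$, with reflected action $\sigma$, such that*
$$|W-\sigma(x,y)|\le CD,\qquad\Big|W_\alpha-\int\alpha\Big|\le CD .$$

The constant $6$ does not depend on $X_0$, and $C$ does not depend on the length of $p$. Both facts are needed below.

*Proof.* Let $\eta>0$ be small. Give $[0,1]$ the measure $\sum_i|u_i|\,ds/\rho(p)$. Cut $[0,1]$ into consecutive intervals $J_1,\dots,J_M$ of equal measure at most $\eta$, with $M\ge2$ minimal. If $M\ge3$, the common measure is at least $\eta/2$.

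For $l<M$, let $K_l=J_l\cup J_{l+1}$, and let $p_l$ be the value of $p$ at the common end of these two intervals. The arc $p(K_l)$ has $g$-length at most $2\eta$. By (6), the functions $\rho$, $\theta$ and $f_{ij}$ on this arc equal their values at $p_l$ up to factors $1+O(\eta)$.

Fix $l$ and put $m_k=\int_{K_l}|u_k|$, so that $\sum_km_k\le3\eta\rho(p_l)$. Choose $j=j_l$ with $m_j$ maximal. Set
$$D_l=\max_km_k|f_{kj}(p_l)|,\qquad D=\sum_lD_l .$$

(1) Suppose that $D_l>0$ and that the maximum is attained at $i$. For $|\chi|=1$, define on $K_l$
$$b_i=\chi|a_i+c|,\qquad b_j=-\chi\frac{m_i}{m_j}|a_j+c| .$$
The other components are zero, and $b=0$ outside $K_l$. Then $\dot c=0$, the velocity $v$ is supported in $K_l$, and $|v|\le m_i$.

Since $\beta_j$ is closed,
$$\sum_k\big(\beta_j[\dot u_k]+(\partial_v\beta_j)[u_k]\big)=\frac d{ds}\,\beta_j(p)[v],$$
and the integral of this over $K_l$ is zero. Subtracting it gives
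$$\dot W_\beta=\int_{K_l}\beta_{ij}[\chi|u_i|]+\int_{K_l}\sum_k(\partial_v\beta_{kj})[u_k].$$
By (8), the first integral is $O(D_l)$. The second is at most
$$C\frac{m_i}{\rho(p_l)}\sum_km_k|f_{kj}(p_l)|=O(\eta D_l).$$
In the same way, $\dot\ell^+\le(2+O(\eta))\,m_i\theta(p_l)\le(2+O(\eta))D_l$. These bounds hold for every $\chi$. If we choose $\chi$ with $\chi f_{ij}(p_l)>0$, then moreover $\dot W=(1+O(\eta))D_l$.

Now fix $\eta$ small enough and add these motions over $l$. Almost every point lies in at most two of the $K_l$. The sum satisfies
$$|\dot W|\ge D/2,\quad\dot\ell^+\le3D,\quad|\dot W_\alpha|\le CD,\quad|v|\le\rho(p),\quad|b_i|\le2|a_i+c| ,$$
and so does its product with any number of modulus $1$. Multiplying by $z/\dot W$ proves (1).

(2) Label the arc $p(J_l)$ by $j_l$, where $j_M=j_{M-1}$. By (8),
$$\Big|W_\beta-\sum_l\int_{p(J_l)}\beta_{j_l}\Big|\le\sum_{l,k}\int_{J_l}|\beta_{kj_l}||u_k|\le CD. \tag{9}$$

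Suppose that the label changes at $p_l$. Then $l\le M-2$, so $M\ge3$. Hence some $k$ satisfies $\int_{J_{l+1}}|u_k|\ge\eta\rho(p_l)/(3N)$. As $J_{l+1}$ lies in both $K_l$ and $K_{l+1}$, we obtain
$$(\rho|f_{j_lj_{l+1}}|)(p_l)\le(\rho|f_{kj_l}|)(p_l)+(\rho|f_{kj_{l+1}}|)(p_l)\le C(D_l+D_{l+1}).$$

If $D$ is small enough, (7) shows that the labelled path is a broken path. It also shows that replacing $(S_{j_l}-S_{j_{l+1}})(p_l)$ by its limit at the cusp costs at most $C(D_l+D_{l+1})$. Summing over $l$ and using (9) proves (2). ∎

#### 4.1.4 Construction of the deformation

**Proposition 4.4.** *The germ $G$ is resurgent. If $\bar X$ is compact, one can take $\#\mathcal S_{Q,L}=O(L^\kappa)$.*

*Proof.* We may assume that $Q$ is a closed disc containing $o$. After reparametrizing and multiplying $L$ by a constant, it suffices to consider $C^1$ paths $\gamma$ with $|\dot x|,|\dot y|,|\dot\xi|\le L$, where $L\ge1$.

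*Step 1: moving the ends.* For a state with ends in $Q$, let all the components of $b^0$ equal
$$h^{-1}\big(\dot x\,\mathbf 1_{[1-h,1]}-\dot y\,\mathbf 1_{[0,h]}\big).$$
Then $\dot c=0$, $|v|\le L$, and $v$ vanishes on $[h,1-h]$. As $h\to0$, the terms containing $v$ in $\dot W_\beta$ and $\dot\ell^+$ tend to zero. So for small $h$, depending on the state, we have $|\dot W|\le C_0L$ and $\dot\ell^+\le C_0L$. The constant $C_0$ depends only on $Q$.

*Step 2: the finite set.* Put $C_1=7C_0+13$. By (H3), we can choose $\bar X_0$ whose interior contains every point at $\theta|dw|$-distance at most $C_1L+1$ from the image of $Q$. If $\bar X$ is compact, take $\bar X_0=\bar X$. Take the corresponding $\rho$ and $\alpha$, and the constant $C$ of Lemma 4.3.

For small $h$, the motion of Step 1 also satisfies $|\dot W_\alpha|\le C'L$, $|v|\le C'L\rho(p)$ and $\|b^0\|\le C'L$. Here $C'$ depends only on $Q$ and $X_0$. Put $C_2=C'+C(C_0+2)+1$.

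Let $\mathcal S_{Q,L}$ consist of the reflected actions of the broken paths with ends in $Q$ and $|\int\alpha|\le C_2L+2$. By Lemma 4.2 this set is finite. If $\bar X$ is compact, $C_2$ does not depend on $L$, so the set has $O(L^\kappa)$ elements.

Only now do we fix a path $\gamma$ that avoids these actions for $t>0$. By the choice of $\xi_0$, it also avoids them at $t=0$. Choose $\delta\in(0,1]$ such that
$$|\xi(t)-\sigma(x(t),y(t))|\ge2\delta\qquad(t\in[0,1],\ \sigma\in\mathcal S_{Q,L}).$$

*Step 3: admissible velocities.* Let $\mathcal O$ be the set of $(t,\mu,a)$ such that $(x(t),y(t),\mu,a)$ is a state with
$$\ell<C_1L+1,\qquad|W_\alpha|<C_2L+1,\qquad W\ne\xi(t).$$
The first inequality keeps $p$ over the interior of $X_0$. The set $\mathcal O$ is open in $[0,1]\times\mathcal M\times\mathcal L$.

We claim that there is a constant $K$ such that, at each point of $\mathcal O$, some motion $(\dot x(t),\dot y(t),b)$ satisfies:

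- (a) $\dot\ell^+<C_1L$ and $|\dot W_\alpha|<C_2L$;
- (b) $\sup_s|v|/\rho(p)<K$ and $\|b\|<K(1+\|a\|)$;
- (c) either $|W-\xi|>\delta$, or $\operatorname{Re}\dfrac{\dot W-\dot\xi}{W-\xi}>0$.

If $|W-\xi|>\delta$, take $b=b^0$.

Suppose instead that $|W-\xi|\le\delta$. Then $D\ge\delta/C$. Otherwise Lemma 4.3(2) would give $\sigma\in\mathcal S_{Q,L}$ with $|\xi-\sigma|<2\delta$. Add to $b^0$ the motion of Lemma 4.3(1), choosing $z$ so that the total motion has $\dot W=\dot\xi+(W-\xi)$. Then (c) holds. We have $|z|\le(C_0+2)L$, which gives (a). Finally, (b) follows from $D\ge\delta/C$ and $|c|\le\|a\|+O(1)$.

Only $K$ depends on $\delta$. The bounds in (a), which determined $\mathcal S_{Q,L}$, do not.

*Step 4: the flow.* At a given point, conditions (a)–(c) are convex in $b$. For a given $b$, they are open in $(t,\mu,a)$. A locally Lipschitz partition of unity on the metric space $\mathcal O$ therefore yields a locally Lipschitz field $b(t,\mu,a)$ that satisfies them everywhere. For each $\mu$, solve
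$$\partial_ta=b(t,\mu,a),\qquad a(0)=0 .$$

Initially $\ell$, $W_\alpha$ and $W$ vanish, and $|\xi_0|\ge2\delta$. As long as the solution exists, (a) and (c) give
$$\ell\le C_1L,\qquad|W_\alpha|\le C_2L,\qquad|W-\xi|\ge\delta. \tag{10}$$

By (b) and Gronwall's inequality, $\|\partial_ta\|$ stays bounded. So $a$ has a limit at the end of its interval of existence. Also by (b), every point $p(s)$ moves with $g$-speed less than $K$. Since $X_0$ is complete for $g$, the paths $p$ converge uniformly in $\tilde X$. The limit is thus a state, and it belongs to $\mathcal O$ by (10).

The solution therefore exists on $[0,1]$. It is continuous in $(t,\mu)$, by continuous dependence on parameters. Proposition 4.1 now continues $G$ along $\gamma$. ∎

### 4.2 Decomposition and consequences

**Lemma 4.5.** *Any analytic continuation of a resurgent germ is resurgent.*

*Proof.* Let the new germ be reached along $\gamma_0$. Let $\gamma$ be a path issuing from its base point and avoiding, for $t>0$, a finite union of hypersurfaces $\xi=\sigma$. For small $t_1$, the old germ continues along $\gamma_0$ followed by $\gamma|_{[0,t_1]}$. It also continues, with the same result, along all nearby paths with the same ends. One of these avoids the hypersurfaces after its initial point, since they have real codimension $2$. So the finite sets of the old germ serve for the new one, once $Q$ is enlarged and a constant is added to $L$. ∎

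*Proof of Theorem 1.1.* Proposition 4.4 gives (1), and gives (3) for $G$.

Suppose that $B_{-1}=0$. The sum $\sum_j\Phi_j$ solves (3) and equals $1$ on $x=y$. Its expansion at $(o,o)$ is therefore $\mathcal R$. Since $\xi_0$ is small, Proposition 3.1 and Lemma A.2 give
$$G(x,y,\xi)=\sum_j\check E_j\big(x,y;\xi-S_j(x)+S_j(y)\big).$$

For $x\ne y$ near $o$, the $N$ points $S_j(x)-S_j(y)$ are distinct. A small turn around the $j$-th adds $\hat\Phi_j$ to $G$. So one germ of $\hat\Phi_j$ is a difference of two continuations of $G$, and is resurgent by Lemma 4.5.

The hypersurface $\xi=S_j(x)-S_j(y)$ is connected. By Proposition 3.1, the germs of $\hat\Phi_j$ at all its points are continuations of that one germ. This proves (2). These operations preserve the bound in (3). ∎

## 5. Applications

### 5.1 Scalar equations

**Corollary 5.1.** *Each of the following equations has a basis of resurgent WKB solutions.*

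1. *The equation $\sum_{k=0}^ra_k(z,\varepsilon)(\varepsilon\partial_z)^k\psi=0$, where $r\ge2$, $a_r=1$, the $a_k$ are rational in $z$ and polynomial in $\varepsilon$, and the discriminant of $\sum a_k(z,0)\zeta^k$ is not identically zero.*
2. *The equation $\varepsilon^2\psi''=V(z,\varepsilon)\psi$, where $V$ is meromorphic in $z\in\mathbb C$ and polynomial in $\varepsilon$, and $\int|V(z,0)|^{1/2}|dz|=\infty$ along every path tending to infinity.*

*Proof.* Apply Theorem 1.1 to the companion system, with $Z$ containing the poles and the turning points. In case (1), take $\bar X=\mathbb P^1$ and put $\infty$ in $Z$. In case (2), take $\bar X=\mathbb C$. Adding to $X$ the points of $Z$ at finite distance gives a complete, locally compact length space. So (H3) follows from the Hopf–Rinow theorem. ∎

In case (2) there may be infinitely many turning points, of unbounded orders.

### 5.2 Turning points of any order

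Let $n\ge1$ and let $F$ be holomorphic on $\mathbb C^*$. Consider
$$\psi''=(z^n\varepsilon^{-2}+F(z))\psi .$$
The study of the case $n\ge2$ is proposed in [R, §6.1]. Put
$$S(z)=\tfrac2{n+2}z^{(n+2)/2},\qquad\mathcal C_n=\{(z,\xi):\xi^2=S(z)^2\}.$$

Let $P=z^{n/2}+\sum_{k\ge1}P_{2k}\varepsilon^{2k}$ be the even part of the formal solution of the associated Riccati equation. Its coefficients lie in $z^{n/2}\mathcal O(\mathbb C^*)$. We normalize the WKB solutions by
$$\psi_\pm=P^{-1/2}\exp\Big(\mp\frac1\varepsilon\int^zP\Big)=e^{\mp S/\varepsilon}\varphi_\pm ,$$
where Laurent series are integrated term by term, with no added constant. Put $\hat\psi(z,\xi)=\hat\varphi_+(z,\xi-S(z))$.

**Theorem 5.2.**

1. *The germ $\hat\psi$ continues along every path that avoids $\mathcal C_n\cup\{z=0\}$ after its initial point.*
2. *If $F$ is entire, the path may also meet $z=0$. Moreover, for each direction $\vartheta$ and each Stokes sector, $\psi_+$ has a major that extends to the universal cover of $\mathbb C^2\setminus\mathcal C_n$ and, over that sector, is holomorphic off the ray $S(z)+e^{\mathrm i\vartheta}\mathbb R_+$.*

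For $n=1$, part (2) says that $\psi_+$ is of Airy type in the sense of [R]. It thus contains the resurgence theorem of that paper for entire $F$.

*Proof.* (1) Apply Theorem 1.1 to the system for $(\psi,\varepsilon\psi')$, with $\bar X=\mathbb P^1$ and $Z=\{0,\infty\}$. The only reflected actions are $\pm S(z)\pm S(y)$. The $(1,2)$ entry of $E_+(z,y)$ is $-\frac12\varphi_+(z)\varphi_-(y)$. So the Borel transform of $\varphi_+(z)\varphi_-(y)$ can be singular only at
$$\zeta=0,\qquad-2S(z),\qquad2S(y),\qquad2S(y)-2S(z). \tag{11}$$

Take $z=y$. Then $1/P(y)=\varphi_+(y)\varphi_-(y)$ has a Borel transform holomorphic on $|\zeta|<2|S(y)|$. Hence $y^{n/2}/P(y)$ is holomorphic on $2|S(y)|>R$ with values in the Banach algebra $\mathcal G_R$ of Lemma A.3, for every $R$.

By that lemma we may invert this function and take its square root in $\mathcal G_R$. Dividing a series without constant term by $\varepsilon$ differentiates its Borel transform, so it preserves the disc of holomorphy. Termwise integration of Laurent series and exponentiation also stay within $\mathcal G_R$. It follows that $h=1/\varphi_-(y)$ belongs to $\mathcal G_R$ whenever $2|S(y)|>R$.

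Now $\varphi_+(z)=hk$ with $k=\varphi_+(z)\varphi_-(y)$, so
$$\hat\varphi_+(z,\zeta)=h_0\hat k(z,\zeta)+\int_0^\zeta\hat h'(\zeta-\zeta')\,\hat k(z,\zeta')\,d\zeta' .$$
Use the coordinate $\tau=\xi/S(z)$. Let $(z(t),\tau(t))$ be a path with $\tau(0)=1$ and $\tau(t)\ne\pm1$ for $t>0$. At time $t$, integrate along $\zeta'=S(z(t))(\tau(t')-1)$, $0\le t'\le t$.

After leaving the origin, these contours avoid the first two points of (11). They lie in a bounded set independent of $y$. For large $|y|$ they also avoid the last two points, and $\zeta-\zeta'$ stays in the disc where $\hat h$ is holomorphic. The formula then gives the continuation.

(2) Both $\hat\psi$ and $\check\varphi_+(z,\xi-S(z))$ are annihilated by
$$\mathcal D=\partial_z^2-z^n\partial_\xi^2-F(z).$$
We use the uniform Cauchy–Kovalevskaya theorem [H, §9.4]. Let $z_1$ range over a compact set, and let $0<\delta\le1$. Cauchy data on $z=z_1$ that are holomorphic for $|\xi-\xi_1|<2\delta$ give a solution on $|z-z_1|<c\delta$, $|\xi-\xi_1|<\delta$. The constant $c>0$ is independent of $z_1$, $\xi_1$ and the data.

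Given a path in $\mathbb C^2\setminus\mathcal C_n$, displace it very slightly so that it avoids $z=0$. The germs along the displaced path extend to polydiscs of fixed size, which cover the original path. Thus any solution of $\mathcal Du=0$ that continues off $\mathcal C_n\cup\{z=0\}$ also continues off $\mathcal C_n$. This applies to $\hat\psi$.

To construct the major, work on $U=\widetilde{\mathbb C^*}\times\mathbb C$ with coordinates $(z,\tau)$. The principal branch of $\hat\psi$ is holomorphic for $\tau\notin(-\infty,-1]$. Since $U\cong\mathbb C^2$, the Cousin problem is solvable on $U$. It gives a function $\Psi$, holomorphic for $\tau\notin[1,\infty)$, such that
$$\Psi-\frac1{2\pi\mathrm i}\hat\psi\log(\tau-1)$$
is holomorphic for $\operatorname{Re}\tau>0$.

Near $\tau=1$, $\Psi$ differs from $\check\varphi_+$ by a holomorphic function. Its jump across the cut is $\hat\psi$. So $\mathcal D\Psi$ is holomorphic on $U$. The uniform theorem also holds with a right-hand side entire in $\xi$. Together with the monodromy theorem, it solves $\mathcal Du=\mathcal D\Psi$ on $U$. Subtracting $u$, we may assume $\mathcal D\Psi=0$.

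Each crossing of the cut changes $\Psi$ by a branch of $\pm\hat\psi$. Hence $\Psi$ continues off $\mathcal C_n\cup\{z=0\}$, and therefore off $\mathcal C_n$. Over a Stokes sector, the ray $S(z)+e^{\mathrm i\vartheta}\mathbb R_+$ misses $-S(z)$. So the cut can be rotated onto this ray without crossing $\tau=-1$. ∎

## 6. Directions for research

### 6.1 Summability

We prove continuation only, and Section 2 shows that no growth estimate holds under (H1)–(H3). With suitable conditions at the poles, one expects Borel summability in generic directions, as obtained in rank two in [N]. Our compactness argument does not give this.

### 6.2 The singularities that occur

Theorem 1.1 gives an upper bound for the singular set. Its polynomial count parallels the support property of Kontsevich and Soibelman [KS]. When $A$ is holomorphic at a turning point, one expects reflections there only between sheets that meet. This question, raised in [S2], is not settled here.

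## A. Appendix: Gevrey series and majors

**Lemma A.1.** *Let $T$ be the solution of (4) normalized at $x_0$. For small $R$, both $\|T\|_R$ and $\|T^{-1}\|_R$ are bounded near $x_0$.*

*Proof.* This is the classical argument with Nagumo norms. On a small disc $|w-w(x_0)|<d\le1$, put $|h|_m=\sup(d-|w-w(x_0)|)^m|h|$. Then $|h'|_{m+1}\le e(m+1)|h|_m$.

If $h'=B_0^{jj}h+k$ and $h(x_0)=0$, integration along radii gives $|h|_m\le C|k|_m$. Also $\sup|B_l|\le C\,l!$. By (4), the numbers $t_m=|T_m|_m$ satisfy
$$t_{m+1}\le C(m+1)t_m+C\sum_{l=0}^m(l+1)!\,t_{m-l}.$$
Since $(l+1)!\,(m-l)!\le(m+1)!$, we get $t_{m+1}/(m+1)!\le2C\sum_{k\le m}t_k/k!$. So $t_m/m!$ grows at most geometrically. For small $R$, a Neumann series then bounds $T^{-1}$. ∎

**Lemma A.2.** *Let $h=\sum_{m\ge m_0}h_m(\mathbf z)\varepsilon^m$ have coefficients holomorphic near $\mathbf z=0$, with $\hat h$ uniformly convergent for $|\zeta|<R$. Let $S(\mathbf z)$ be holomorphic, with $S(0)=0$. For $0<|\xi|<R$, the Taylor coefficients in $\mathbf z$ of $\check h(\mathbf z;\xi-S(\mathbf z))$ are the majors of those of $e^{-S/\varepsilon}h$.*

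*Proof.* Taylor's formula gives $\check h(\xi-S)=\sum_k(-S)^k\partial_\xi^k\check h/k!$, and $\partial_\xi^k\check h$ is the major of $\varepsilon^{-k}h$. Only finitely many $k$ contribute to each coefficient. ∎

**Lemma A.3.** *In the Banach algebra $\mathcal G_R=\{h\in\mathbb C[[\varepsilon]]:\|h\|_R<\infty\}$, the spectrum of $h$ is $\{h_0\}$.*

*Proof.* Polynomials are dense, and $\|\varepsilon^m\|_R^{1/m}\to0$. So the only character is $h\mapsto h_0$. ∎
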